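# SECOND DERIVATIVES OF THE PRESSURE AND THE TEMPERATURE IN HELE-SHAW AND STEFAN FLOWS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study the Hessian of the potential in two classical moving boundary problems, the one-phase Stefan problem $\partial_t(\theta+\chi_\Omega)=\Delta\theta$ and the Hele-Shaw flow $\partial_t\chi_\Omega=\Delta p$. The equations control only the trace of this matrix, and the moving boundary develops singularities. We prove, in every dimension and through all interior singularities, that the full spatial Hessian is a locally finite measure, so that the heat flux and the Darcy velocity have bounded variation. Moreover, within the liquid phase the Hessian belongs to $L^q$ up to the free boundary, for every $q<5/3$. The exponent is optimal: our a priori estimates fail for every $q>5/3$. The proof combines a count of the places at which the front is ever far from flat with a bound on its speed, obtained from the orthogonality of nested equilibrium potentials.

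## Contents

1. Introduction
2. Governing equations — two model flows
3. The flatness scale of the front
4. A capacity bound for the speed of the front
5. Second derivatives of the temperature
6. Hele-Shaw flow and the critical exponent
7. Concluding remarks
8. Appendix. A maximal inequality for orthogonal sums

## 1. Introduction

A melting front, like the boundary of a fluid injected into a Hele-Shaw cell, moves with the gradient of a potential that vanishes on it. This velocity field jumps across the front, so the natural question is whether it has bounded variation. The equations only show that its divergence is a measure. That is, they control the sum of the eigenvalues of the velocity gradient, and not their differences. No general elliptic estimate closes this gap. The second derivatives of a Lipschitz subharmonic function need not be measures [11], and those of a solution of the Dirichlet problem with smooth data need not be integrable, even in a $C^1$ domain [17]. The domains produced by our flows are not even Lipschitz, since fronts collide and holes close.

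The geometry of these fronts is by now well understood. They are smooth outside a singular set [2, 19], and the temperature is continuous [4]. The singular set is analyzed in [22, 20, 12, 13]; consult also the recent work [7]. Less is known about derivatives of the potential near that set. For Hele-Shaw models of tumor growth one has $\nabla p\in L^4$ and the degenerate bound $p|D^2p|^2\in L^1$, see [21, 8]. The lack of a $BV$ bound, which is the hypothesis of the transport theory in [1], is the main obstacle addressed by Jacobs [16], who treats the porous medium equation and its Hele-Shaw limit on the premise that the pressure gradient is not $BV$. To our knowledge it was not known, for either of our two models in several dimensions, whether the Hessian is a measure.

We answer this question, and we also identify the integrability threshold. Away from the region initially occupied by the liquid, we prove the following.

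1. The spatial Hessians of the Stefan temperature $\theta$ and of the Hele-Shaw pressure $p$ are locally finite measures (Theorems 5.4 and 6.1).
2. In the liquid phase $\Omega$, and up to the free boundary,
$$D^2\theta,\ D^2p\in L^q_{x,t}\qquad\text{for all } q<\tfrac53 .$$
The bounds are a priori ones. They involve the maximum of the potential and no information on the shape of the front (Theorems 5.3 and 6.1).
3. These a priori bounds are false for every $q>5/3$, in every dimension $n\ge2$ (Theorem 6.2).

Two effects determine the exponent. If the front is smooth at scale $\rho$ and moves with speed $v$, then the Hessian nearby has size $v/\rho$. The front crosses each point of space at most once, so one expects the space-time integral of the $q$-th power of the Hessian to behave like $\int(v/\rho)^{q-1}dx$. Up to arbitrarily small losses, $1/\rho$ is integrable and $v$ is square integrable. Hölder's inequality then allows $q-1<2/3$.

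Sections 3–5 turn this outline into a proof, after the two models have been set up in §2.

In §3 we estimate the set where $\rho$ is small. Counting balls according to a regularity scale is an idea of Cheeger and Naber [6]. The use of monotonicity in time to handle all singular times at once goes back to Monneau [22] and is central to [12, 13].

In §4 we bound the speed. Formally, Hadamard's variational formula bounds $\int v^2dx$ by the total loss of capacity of the solid, a fact related to the $L^4$ estimate quoted above. We prove a discrete version which needs no regularity of the front.

The two bounds are combined in §5. In §6 we pass to the Hele-Shaw flow and test the result on thin ellipses. Open issues are listed in §7, and the Appendix recalls the Rademacher–Menshov inequality used in §4.

## 2. Governing equations — two model flows

Throughout, $n\ge2$, and $\nabla$, $D^2$ act on the space variables. For $X=(x,t)$ we write
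$$\|X\|=\max\{|x|,|t|^{1/2}\},\qquad Q_r(X)=B_r(x)\times(t-r^2,t+r^2),\qquad \pi(X)=x .$$

### 2.1. The one-phase Stefan problem

In a region initially filled with ice, the time integral $u$ of the temperature solves a parabolic obstacle problem [9, 14]. Accordingly, by a *solution* we mean a continuous function $u$ which satisfies, in the sense of distributions,
$$\Delta u-\partial_tu=\chi_{\{u>0\}},\qquad u\ge0,\qquad 0\le\partial_tu\le\Theta . \tag{2.1}$$
Unless stated otherwise, the domain is $B_1\times(0,T)$ with $T>2$. We fix $L\geq 1$ and assume $0<\Theta\le L$. The constants $C$ depend only on $n$, $L$ and the exponents that appear in each statement. In particular, they do not depend on $T$ or $\Theta$.

The temperature, the liquid phase, the free boundary and the ice at time $t$ are
$$\theta=\partial_tu,\qquad \Omega=\{u>0\},\qquad\Gamma=\partial\Omega,\qquad\Lambda_t=\{x:u(x,t)=0\}.$$
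The sets $\Lambda_t$ decrease with $t$. Differentiating (2.1) we find
$$\Delta\theta-\partial_t\theta=\mu:=\partial_t\chi_\Omega\ge0 . \tag{2.2}$$
The measure $\mu$ is carried by $\Gamma$. For fixed $x$ the function $\chi_\Omega(x,\cdot)$ jumps at most once, and hence
$$\mu\big(A\times(0,T)\big)\le|A|\qquad\text{for Borel sets }A\subset B_1. \tag{2.3}$$

### 2.2. Hele-Shaw flow

Here the time integral of the pressure solves an elliptic obstacle problem at each time [10]. By a *Hele-Shaw flow* we mean a continuous function $u\ge0$ on $B_2\times[0,1]$ such that
$$\Delta u(\cdot,t)=\chi_{\{u(\cdot,t)>0\}},\qquad 0\le u(\cdot,t)-u(\cdot,s)\le t-s\quad\text{for } s\le t. \tag{2.4}$$
The pressure is $p=\partial_tu\in[0,1]$, and again $\Omega=\{u>0\}$. After rescaling, (2.4) describes any injection flow with bounded pressure, away from the initial fluid and the sources. No regularity of $p$ in time is assumed.

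### 2.3. Classical facts

Let $u$ solve (2.1). Then $0\le\Delta u\le1+L$, with $\Delta u\ge1$ in $\Omega$. The Harnack inequality and the maximum principle give the usual growth and nondegeneracy bounds [3],
$$u(y,s)\le C\big(|y-x|^2+|s-t|\big)\quad\text{if } u(x,t)=0,\ |x|\le\tfrac34,\ |y-x|<\tfrac18, \tag{2.5}$$
$$\sup_{B_r(x)}u(\cdot,t)\ge\frac{r^2}{2n}\quad\text{if }(x,t)\in\overline\Omega,\ B_r(x)\subset B_1. \tag{2.6}$$
A locally bounded sequence of solutions has a subsequence which converges locally uniformly to a solution.

We shall use three deeper results.

**(A) Continuity** [4]. The temperature $\theta$ is continuous, and vanishes outside $\Omega$.

**(B) Global solutions** [2, 3, 5]. Let $U$ solve (2.1) in $\mathbb R^n\times\mathbb R$, with $U\le C(|x|^2+|t|)$. Then $U$ is independent of $t$ and convex. If its zero set has nonempty interior and contains the origin on its boundary, then $a^{-2}U(ax)$ converges locally uniformly, as $a\to0$, to $\frac12(x\cdot e)_+^2$ for some unit vector $e$.

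**(C) Flat fronts are smooth** [2, 19, 5]. There is $\varepsilon_0=\varepsilon_0(n,L)>0$ with the following property. Suppose that a solution in $Q_1$ satisfies $|u-\frac12(x\cdot e)_+^2|\le\varepsilon_0$ there. Then, in $Q_{1/2}$, the set $\Omega$ is the region above the graph, in the direction $e$, of a smooth function of the remaining space variables and time. This function has $C^3$ norm at most $C$, and $u$ is smooth up to its graph.

We may assume $\varepsilon_0<1/(32n)$. By (2.2) the temperature is subcaloric, so it obeys the mean value inequality
$$\theta(x,t)\le Cr^{-n-2}\iint_{B_r(x)\times(t-r^2,t)}\theta . \tag{2.7}$$

Our estimates will be proved in the first of the two cylinders
$$\mathcal D=B_{1/2}\times(1,T-1),\qquad\mathcal D'=B_{5/8}\times(\tfrac78,T-\tfrac78).$$

## 3. The flatness scale of the front

Set $r_i=2^{-i}$ for $i\ge7$. We call a point $X=(x,t)\in\Gamma\cap\mathcal D'$ *$r$-flat* if, for some unit vector $e$,
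$$\big|r^{-2}u(x+ry,t+r^2s)-\tfrac12(y\cdot e)_+^2\big|\le\varepsilon_0\qquad\text{for }(y,s)\in Q_1 .$$
Let $\rho(X)$ be the largest $r_i$ for which $X$ is $r_i$-flat, with $\rho(X)=0$ if there is none. This splits $\Gamma\cap\mathcal D'$ into the Borel sets
$$\Gamma_i=\{\rho=r_i\},\qquad\Sigma=\{\rho=0\}.$$
By (C) and Taylor's formula, all free boundary points close to a flat point are flat at small scales. Thus $\Sigma$ is relatively closed in $\mathcal D'$. It is the usual singular set.

**Lemma 3.1** (Flat points). *Let $X=(x,t)\in\Gamma_i$ and $r=r_i$. Then*
$$|D^2\theta|\le Cr^{-n-4}\iint_{Q_{r/2}(X)}\theta\qquad\text{in }\Omega\cap Q_{r/8}(X), \tag{3.1}$$
$$\mu\big(Q_{r/4}(X)\big)\le Cr^{-2}\iint_{Q_{r/2}(X)}\theta . \tag{3.2}$$
*Moreover, $B_r(x)$ contains a closed ball of radius $r/4$ which lies in $\Lambda_s$ for all $s<t+r^2$.*

*Proof.* We rescale to $X=0$, $r=1$. The function $\theta$ is caloric in $\Omega$ and vanishes on the smooth graph given by (C). The boundary Schauder estimate bounds $|D^2\theta|$ in $\Omega\cap Q_{1/8}$ by $C\sup_{Q_{1/4}}\theta$, and (2.7) yields (3.1). Testing (2.2) with a cutoff function gives (3.2).

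Finally, let $y\in B_{1/4}(-e/2)$ and $|s|<1$. Then $u(\cdot,s)\le\varepsilon_0<1/(32n)$ on $B_{1/4}(y)$, so $u(y,s)=0$ by (2.6). Continuity and monotonicity in time give the last assertion. □

At a point which is not flat, the ice is thin at all larger scales.

**Lemma 3.2** (Thin ice). *For each $\eta\in(0,1)$ there is $\delta=\delta(\eta,n,L)\in(0,1)$ with the following property. If $X=(x,t)\in\Gamma\cap\mathcal D'$, $R\le\delta$ and $\rho(X)<\delta R$, then for some unit vector $e$,*
$$\Lambda_t\cap B_R(x)\subset\{y:|e\cdot(y-x)|\le\eta R\}.$$

*Proof.* Suppose the assertion fails with $\delta=1/k$, for solutions $u_k$, points $X_k=(x_k,t_k)$ and radii $R_k\le1/k$. By (2.5), a subsequence of
$$U_k(y,s)=R_k^{-2}u_k(x_k+R_ky,\,t_k+R_k^2s)$$
converges locally uniformly to a global solution $U$. By (B), $U$ is stationary and convex. By (2.6), the origin is a boundary point of the convex set $Z=\{U=0\}\subset\mathbb R^n$.

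If $Z$ has empty interior, it lies in a hyperplane $e^\perp$. Then $U$ has a positive minimum on $\overline B_1\cap\{|e\cdot y|\ge\eta\}$, and so does $U_k(\cdot,0)$ for large $k$. This contradicts the choice of $u_k$.

Otherwise, (B) provides $a_0\in(0,1)$ such that $a^{-2}U(ay)$ is within $\varepsilon_0/2$ of $\frac12(y\cdot e)_+^2$ on $B_1$, for all $a\le a_0$. For large $k$, the point $X_k$ is therefore flat at the dyadic scale lying in $(a_0R_k/2,a_0R_k]$. This contradicts $\rho(X_k)<R_k/k$. □

Since ice never reappears, a slab which contains it at one time contains it at all later times. This lets us count over all times at once.

**Lemma 3.3** (Counting). *Let $\kappa>0$ and $0<r<1$. Every $r$-separated subset of $\pi(\{\rho\le r\})$ has at most $Cr^{1-n-\kappa}$ points. In particular, $|\pi(\Sigma)|=0$ and $\mu(\Sigma)=0$.*

*Proof.* Let $S$ be such a subset. It is finite. For each $x\in S$ choose a time $t(x)$ with $\rho(x,t(x))\le r$. Let $\eta$ and $\delta$ be as in Lemma 3.2.

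Consider a nonempty set $A\subset S$ of diameter less than $R$, where $r/\delta<R\le\delta$. Choose $x\in A$ for which $t(x)$ is smallest. By monotonicity,
$$A\subset\Lambda_{t(x)}\cap B_R(x).$$
Lemma 3.2 places $A$ in a slab of width $2\eta R$. Hence $A$ splits into at most $C_n\eta^{1-n}$ sets of diameter less than $\eta R$. We now fix $\eta$ so that $C_n\le\eta^{-\kappa}$, and this fixes $\delta$.

Split $S$ into at most $C$ sets of diameter less than $\delta$, and repeat the above step. Stop at the first $k\geq 0$ with $\eta^k\delta\le r/\delta$, so that $\eta^{-k}\le C/r$. At that stage there are at most
$$C\eta^{-k(n-1+\kappa)}\le Cr^{1-n-\kappa}$$
sets. Each has diameter less than $r/\delta$, and so contains at most $C$ points of $S$. This proves the count.

It follows that $|\pi(\Sigma)|\le Cr^{1-\kappa}$ for every $r$, so $|\pi(\Sigma)|=0$. Then $\mu(\Sigma)=0$ by (2.3). □

## 4. A capacity bound for the speed of the front

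Let $K\subset\overline B_{3/4}$ be a finite union of closed balls. Let $w_K$ be the function of least $H^1(\mathbb R^n)$ norm among those equal to $1$ on $K$, and set $\varphi_K=1-w_K$. The complement of $K$ satisfies the exterior ball condition, so $\varphi_K$ is continuous. It satisfies
$$\varphi_K=0\ \text{ on }K,\qquad -\Delta\varphi_K+\varphi_K=1,\quad 0<\varphi_K\le1\ \text{ off }K .$$
Comparison with $K=\overline B_{3/4}$ gives
$$\|w_K\|_{H^1}\le C,\qquad\varphi_K\ge c_0(n)>0\ \text{ on }\partial B_{7/8}. \tag{4.1}$$

The temperature is dominated by this potential for as long as $K$ remains frozen.

**Lemma 4.1** (Comparison). *If $t\ge\frac12$ and $K\subset\Lambda_t$, then $\theta(\cdot,t)\le C\Theta\varphi_K$ in $B_{7/8}$.*

*Proof.* Write $\varphi=\varphi_K$ and $A=\max\{2,1/c_0\}$. For $0<s\le\frac14$ set
$$v(x,s)=\Theta^{-1}\theta\big(x,t-\tfrac14+s\big),\qquad b(x,s)=\frac{A\varphi(x)}s .$$
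The function $v$ is continuous and subcaloric, it is at most $1$, and it vanishes for $x\in K$. Thus $v\le b$ in $B_{7/8}\times(0,\frac14]$, except possibly on
$$\mathcal O=\{(x,s):x\in B_{7/8}\setminus K,\ \ A\varphi(x)<s\le\tfrac14\}.$$
In $\mathcal O$ we have $\varphi\le\varphi/s\le\frac12$, and therefore
$$\partial_sb-\Delta b=\frac As\Big(1-\varphi-\frac\varphi s\Big)\ge0 .$$
By (4.1), $\overline{\mathcal O}$ does not meet $\{|x|=7/8\}$. At a point of $\overline{\mathcal O}\setminus\mathcal O$ there are two possibilities. Either $x\in K$, and then $v\to0$ while $b\ge0$. Or $A\varphi(x)=s>0$, and then $b=1$. The maximum principle gives $v\le b$ in $\mathcal O$. It remains to take $s=\frac14$. □

In the next lemma $\lambda_j/r$ plays the role of the speed of the front near $x_j$. Note that the times $t_j$ are unrelated to each other.

**Lemma 4.2** (Capacity bound). *Let $r\le2^{-7}$, and let $x_1,\dots,x_N\in B_{5/8}$ be $r$-separated. Suppose that $t_j\in(\frac34,T)$, and that $\Lambda_{t_j}$ contains a closed ball $D_j\subset B_{2r}(x_j)$ of radius $r/4$. Let $\lambda_j$ be the supremum of $\theta$ over $B_{2r}(x_j)\times(\frac34,t_j)$. Then*
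$$\sum_{j=1}^N\lambda_j^2\le C\Theta^2r^{2-n}\log^2(1/r). \tag{4.2}$$

*Proof.* Relabel so that $t_1\le\dots\le t_N$, and put
$$K_j=D_j\cup\dots\cup D_N,\qquad w_j=w_{K_j},\qquad\varphi_j=1-w_j .$$
By monotonicity, $K_j\subset\Lambda_t$ for all $t\le t_j$. The mean value inequality (2.7) and Lemma 4.1 give
$$\lambda_j\le C\Theta r^{-n}\int_{B_{3r}(x_j)}\varphi_j .$$
Since $\varphi_j$ vanishes on $D_j$, the Cauchy–Schwarz and Poincaré inequalities yield
$$\lambda_j^2\le C\Theta^2r^{2-n}\int_{B_{3r}(x_j)}|\nabla w_j|^2 .$$
The balls $B_{3r}(x_j)$ have bounded overlap. Hence
$$\sum_j\lambda_j^2\le C\Theta^2r^{2-n}\int_{\mathbb R^n}\max_j|\nabla w_j|^2 . \tag{4.3}$$

For $j\le k$ the difference $w_j-w_k$ vanishes on $K_k$. By the minimality of $w_k$, it is orthogonal to $w_k$ in $H^1$. Thus $\langle w_j,w_k\rangle_{H^1}=\|w_k\|_{H^1}^2$ for $j\le k$. Setting $w_{N+1}=0$, we conclude that the increments $d_j=w_j-w_{j+1}$ are mutually orthogonal in $H^1$, and that
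$$\sum_j\|d_j\|_{H^1}^2=\|w_1\|_{H^1}^2\le C .$$
The $w_j$ are the partial sums of $d_N,\dots,d_1$. By Lemma 8.1, the integral in (4.3) is at most $C\log^2(2N)$. Since $N\le Cr^{-n}$, (4.2) follows. □

## 5. Second derivatives of the temperature

### 5.1. The contribution of one scale

Fix $i$ with $\Gamma_i\ne\emptyset$, and write $r=r_i$. Choose a maximal $r$-separated subset $x_1,\dots,x_N$ of $\pi(\Gamma_i)$. Define
$$t_j=\tfrac12r^2+\sup\{t:(x,t)\in\Gamma_i,\ |x-x_j|<r\},\qquad E_i=\bigcup_{j=1}^NB_{2r}(x_j)\times(\tfrac34,t_j),$$
and set
$$g_i=r_i^{-2}\,\theta\,\chi_{E_i}.$$
If $\Gamma_i=\emptyset$, we set $g_i=0$. By construction,
$$Q_{r/2}(X)\subset E_i\qquad\text{for every }X\in\Gamma_i. \tag{5.1}$$

**Lemma 5.1** (One scale). *For $1\le q<5/3$ there is $\beta=\beta(q)>0$ such that*
$$\|g_i\|_{L^q}\le C\,\Theta^{1-1/q}\,r_i^{\beta}.$$

*Proof.* For each $j$ there is a point $(y,s)\in\Gamma_i$ with $|y-x_j|<r$ and $s+r^2>t_j$. By Lemma 3.1, $\Lambda_{t_j}$ contains a closed ball of radius $r/4$ inside $B_{2r}(x_j)$. Hence Lemma 4.2 applies. Furthermore, (2.5) gives
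$$\int_{3/4}^{t_j}\!\int_{B_{2r}(x_j)}\theta\le\int_{B_{2r}(x_j)}u(\cdot,t_j)\le Cr^{n+2}. \tag{5.2}$$
We combine (5.2) first with Lemma 3.3 and then with Lemma 4.2:
$$\iint g_i\le CNr^n\le Cr^{1-\kappa},\qquad\iint g_i^3\le Cr^{n-4}\sum_j\lambda_j^2\le C\Theta^2r^{-2}\log^2(1/r).$$
Hölder's inequality now yields
$$\iint g_i^q\le\Big(\iint g_i\Big)^{\frac{3-q}2}\Big(\iint g_i^3\Big)^{\frac{q-1}2}\le C\,\Theta^{q-1}\,r^{\frac{5-3q}2-\kappa}\,\log^{q-1}(1/r).$$
We conclude by choosing $\kappa=(5-3q)/4$. □

### 5.2. Summing over the scales

Introduce the kernels
$$k_i(x,t)=\big(r_i+\|(x,t)\|\big)^{-n-2}\chi_{\{|x|\le2\}},\qquad\|k_i\|_{L^1(\mathbb R^{n+1})}\le Ci. \tag{5.3}$$

**Lemma 5.2** (Pointwise bound). *In $\Omega\cap\mathcal D$ we have*
$$|D^2\theta|\le C\Theta+C\sum_{i\ge7}k_i*g_i .$$

*Proof.* Fix $X\in\Omega\cap\mathcal D$. If $\|X-Y\|<r_i/8$ for some $i$ and some $Y\in\Gamma_i$, then (3.1) and (5.1) give $|D^2\theta(X)|\le C(k_i*g_i)(X)$. We may therefore assume that
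$$\|X-Y\|\ge r_i/8\qquad\text{for all }i\text{ and all }Y\in\Gamma_i. \tag{5.4}$$

Take $\zeta\in C_c^\infty(\mathcal D')$ with $0\le\zeta\le1$ and $\zeta=1$ on $B_{9/16}\times(\frac{15}{16},T-\frac{15}{16})$, with derivatives bounded independently of $T$. By (2.2),
$$(\partial_t-\Delta)(\zeta\theta)=-\zeta\mu+\theta(\partial_t\zeta+\Delta\zeta)-2\operatorname{div}(\theta\nabla\zeta).$$
We convolve with the heat kernel $G$, which satisfies $|D^mG(Z)|\le C\|Z\|^{-n-m}$. The last two terms are supported in $B_1\times\mathbb R$, at parabolic distance at least $1/16$ from $X$. They contribute at most $C\Theta$ to $D^2\theta(X)$. This bound is uniform in $T$, because $|t|^{-1-n/2}$ is integrable at infinity.

Since $X$ lies outside the support of $\mu$, and $\mu(\Sigma)=0$, we obtain from (5.4)
$$|D^2\theta(X)|\le C\Theta+C\int_{\Gamma\cap\mathcal D'}\frac{d\mu(Y)}{\|X-Y\|^{n+2}}\le C\Theta+C\sum_i\int_{\Gamma_i}k_i(X-Y)\,d\mu(Y).$$

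Cover $\Gamma_i$ by cylinders $Q_{r_i/4}(Y_l)$ whose centers form a maximal $r_i/4$-separated subset of $\Gamma_i$, in the parabolic distance. The cylinders $Q_{r_i/2}(Y_l)$ have bounded overlap, and on each of them $k_i(X-\cdot)$ varies by a bounded factor. By (3.2) and (5.1),
$$\int_{\Gamma_i}k_i(X-Y)\,d\mu(Y)\le C\sum_lk_i(X-Y_l)\iint_{Q_{r_i/2}(Y_l)}g_i\le C\,(k_i*g_i)(X).$$
Summation over $i$ gives the assertion. □

We have arrived at our main estimate.

**Theorem 5.3** (Integrability up to the front). *Let $u$ solve the Stefan problem (2.1) in $B_1\times(0,T)$, with $\Theta\le L$. For every $1\le q<5/3$,*
$$\iint_{\Omega\cap\mathcal D}|D^2\theta|^q\,dx\,dt\le C(n,L,q)\,\big(\Theta^{q-1}+T\Theta^q\big). \tag{5.5}$$

*Proof.* By Lemma 5.2, Young's inequality, (5.3) and Lemma 5.1,
$$\|D^2\theta\|_{L^q(\Omega\cap\mathcal D)}\le C\Theta T^{1/q}+C\Theta^{1-1/q}\sum_{i\ge7}i\,2^{-\beta i},$$
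and the series converges. □

### 5.3. Bounded variation

It remains to show that the distributional Hessian has no additional part on the singular set. Let $\nu$ be the spatial unit normal to the smooth part of the front.

**Theorem 5.4** ($BV$ bound). *Under the assumptions of Theorem 5.3, the distributional spatial Hessian of $\theta$ in $\mathcal D$ is the measure*
$$\chi_\Omega\,D^2\theta\,dx\,dt+\nu\otimes\nu\,\mu . \tag{5.6}$$
*Its total mass is at most $C(n,L)(1+T\Theta)$. For almost every $t\in(1,T-1)$, the field $\nabla\theta(\cdot,t)$ is a special function of bounded variation in $B_{1/2}$.*

*Proof.* The measure (5.6) is well defined because $\mu(\Sigma)=0$. Its mass is bounded as stated, by (2.3) and by (5.5) with $q=1$.

Away from $\Sigma$ the front is a smooth graph, and $\theta$ is smooth up to it and vanishes on it. The singular part of the Hessian there is $\nu\otimes\nu\,|\nabla\theta|\,d\mathcal H^{n-1}dt$ on $\Gamma$. Taking the trace and comparing with (2.2), we find $\mu=|\nabla\theta|\,d\mathcal H^{n-1}dt$. Thus (5.6) is the Hessian in the open set $\mathcal D\setminus\Sigma$.

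Let $\Sigma_r$ be the parabolic $r$-neighborhood of $\Sigma$, with $r$ small. Take a maximal $r$-separated set $\{x_j\}\subset\pi(\Sigma)$, and put
$$t_j=r^2+\sup\{t:(x,t)\in\Sigma,\ |x-x_j|<r\}.$$
Then $\Sigma_r\subset\bigcup_jB_{2r}(x_j)\times(0,t_j)$. By (2.5), $u(\cdot,t_j)\le Cr^2$ on $B_{2r}(x_j)$. Arguing as in (5.2), and using Lemma 3.3 with $\kappa=\frac12$, we get
$$r^{-2}\iint_{\Sigma_r}\theta\le Cr^{1/2}. \tag{5.7}$$

Choose smooth functions $0\le\xi_r\le1$ which vanish near $\Sigma$, equal $1$ outside $\Sigma_r$, and satisfy $r|\nabla\xi_r|+r^2|D^2\xi_r|\le C$. For $\psi\in C_c^\infty(\mathcal D)$, the integral $\iint\theta\,D^2(\psi\xi_r)$ equals the integral of $\psi\xi_r$ against (5.6). Let $r\to0$. The first integral tends to $\iint\theta\,D^2\psi$, by (5.7). The second tends to the integral of $\psi$ against (5.6), by dominated convergence. Hence (5.6) is the Hessian in all of $\mathcal D$.

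Slicing in time gives the last assertion. □

## 6. Hele-Shaw flow and the critical exponent

### 6.1. Vanishing specific heat

The dependence on $\Theta$ and $T$ in (5.5) is exactly what is needed to pass to the quasi-static limit.

**Theorem 6.1** (Hele-Shaw flow). *Let $u$ be a Hele-Shaw flow (2.4), with pressure $p$. For every $1\le q<5/3$,*
$$\int_0^1\!\int_{B_{1/2}\cap\{u(\cdot,t)>0\}}|D^2p|^q\,dx\,dt\le C(n,q). \tag{6.1}$$
*Moreover, the distributional spatial Hessian of $p$ is a measure of mass at most $C(n)$ on $B_{1/2}\times(0,1)$. Thus $\nabla p\in L^1\big(0,1;BV(B_{1/2})\big)$.*

*Proof.* Extend $u$ to all $t\in\mathbb R$, independently of time for $t\le0$ and for $t\ge1$. For $0<\sigma<1$, let $u_\sigma\ge0$ solve the parabolic obstacle problem
$$\Delta u_\sigma-\sigma\partial_tu_\sigma=\chi_{\{u_\sigma>0\}}\quad\text{in }B_1\times\mathbb R,$$
with $u_\sigma=u$ on $\partial B_1\times\mathbb R$ and for $t\le0$. For existence and the comparison principle we refer to [14].

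Comparison with time translates gives
$$u_\sigma(\cdot,t)\le u_\sigma(\cdot,t+h)\le u_\sigma(\cdot,t)+h,\qquad h>0.$$
Hence $p_\sigma=\partial_tu_\sigma$ takes values in $[0,1]$, and $\chi_{\{u_\sigma>0\}}\le\Delta u_\sigma\le1+\sigma$. Comparison for the elliptic obstacle problem at each time then yields
$$u_\sigma\le u\le u_\sigma+\frac\sigma{2n}(1-|x|^2).$$
So $u_\sigma\to u$ uniformly, and $p_\sigma\to p$ in the sense of distributions. Every compact subset of $\Omega\cap(B_1\times\mathbb R)$ lies in $\{u_\sigma>0\}$ for small $\sigma$.

The function $u_\sigma(x,\sigma(s-2))$ solves (2.1) in the variables $(x,s)$, with $T=4+1/\sigma$, $\Theta=\sigma$, $L=1$ and $\theta=\sigma p_\sigma$. Theorem 5.3 gives
$$\int_0^1\!\int_{B_{1/2}\cap\{u_\sigma>0\}}|D^2p_\sigma|^q\,dx\,dt\le C\sigma^{1-q}\big(\sigma^{q-1}+T\sigma^q\big)\le C .$$
In the same way, Theorem 5.4 bounds the mass of the distributional Hessian of $p_\sigma$ by $C(1+T\sigma)\le C$. Lower semicontinuity gives the mass bound for $p$, and (6.1) for $q>1$. The case $q=1$ follows by Hölder's inequality. □

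### 6.2. Thin ellipses

The two effects described in the Introduction are extremal at the same time at the tip of a thin shrinking ellipse. Elliptical Hele-Shaw solutions are classical, see e.g. [15]. We include the short construction.

**Theorem 6.2** (Optimality). *Let $n\ge2$ and $q>5/3$. The left side of (6.1) is unbounded over Hele-Shaw flows (2.4) with smooth fronts. Consequently (5.5) fails for such $q$ as well.*

*Proof.* We construct planar flows, with $z=x_1+ix_2$. For $n>2$ we take them independent of the remaining variables.

Let $0<a\le\frac12$, let $E=\{x_1^2+x_2^2/a^2\le1\}$, and put $c=\sqrt{1-a^2}$. The Green function of the exterior of $E$ with pole at infinity is
$$H(z)=\log\frac{|z+\sqrt{z^2-c^2}|}{1+a},\qquad\text{and}\qquad|D^2H|=\frac{\sqrt2\,|z|}{|z^2-c^2|^{3/2}} .$$
We set $H=0$ in $E$.

By Newton's theorem, the potential $V=\frac1{2\pi}\log|\cdot|*\chi_E$ agrees in $E$ with an even quadratic polynomial $P$. The $C^1$ function $U=P-V$ vanishes in $E$ and satisfies $\Delta U=1-\chi_E$. Therefore $x\cdot\nabla U-2U$ vanishes on $E$ and is harmonic outside $E$. At infinity it equals $a\log|x|+O(1)$, because $|E|=\pi a$. It follows that
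$$x\cdot\nabla U-2U=aH. \tag{6.2}$$
Integrating (6.2) along rays shows that $U>0$ outside $E$.

Now set
$$u(x,t)=\lambda^2U(x/\lambda),\qquad\lambda=\lambda(t)=\max\{\tfrac14-t/a,\ \tfrac18\}.$$
Each $u(\cdot,t)$ solves the obstacle problem, with zero set $\lambda E$. By (6.2), the pressure is $p=\lambda H(z/\lambda)$ for $t<a/8$, and it vanishes afterwards. In $B_2$ we have $0\le p\le\frac14\log33<1$. Thus (2.4) holds.

The disc $|z-1-2a^2|<a^2$ lies outside $E$. On it, $|z|\ge1$, $|z-c|\le4a^2$ and $|z+c|\le3$, so that $|D^2H|\ge(12a^2)^{-3/2}$. The disc has area $\pi a^4$, and the motion lasts for a time $a/8$. Hence the left side of (6.1) is at least a positive constant, depending on $n$ and $q$, times
$$a\cdot a^4\cdot a^{-3q}=a^{5-3q}.$$
This tends to infinity as $a\to0$.

Finally, the derivation of (6.1) from (5.5) in §6.1 is valid for any $q>1$. So (5.5) cannot hold for $q>5/3$. □

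## 7. Concluding remarks

We have shown that in both models the velocity field has bounded variation, and that the a priori integrability of its gradient in the liquid phase changes at $q=5/3$. We end with one application and with what remains open.

*Remark* 7.1. Tumor growth. Consider a patch solution $\varrho=\chi_{\Omega_t}$ of the incompressible growth model $\partial_t\varrho-\Delta p=\varrho$, see [21]. The function $u=\int_0^te^{t-s}p\,ds$ satisfies $\Delta u=\chi_{\{u>0\}}$ outside $\overline{\Omega_0}$, and $\partial_tu=p+u\geq 0$ is locally bounded. Since $D^2u$ is locally bounded there [3], the conclusions of Theorem 6.1 hold locally for $p=\partial_tu-u$. Our argument does not cover the variable growth rates considered in [16].

*Remark* 7.2. The endpoint. The ellipses of §6.2 do not rule out (6.1) at $q=5/3$, and our proof loses a small power in Lemma 3.3 and a logarithm in Lemma 4.2. The endpoint is left open. Note also that Theorem 6.2 concerns the a priori bound; an individual flow may be more regular.

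*Remark* 7.3. The Stefan problem on a fixed time interval. The failure of (5.5) above $5/3$ comes from low temperatures acting over long times. We do not know the best exponent for the Stefan problem when the constant is allowed to depend on $T$ and $\Theta$ in an arbitrary way.

## 8. Appendix. A maximal inequality for orthogonal sums

The following is the Rademacher–Menshov inequality, see e.g. [18], in the form needed in §4.

**Lemma 8.1.** *Let $d_1,\dots,d_N$ be mutually orthogonal in $H^1(\mathbb R^n)$. Then*
$$\int_{\mathbb R^n}\max_{k\le N}\big|\nabla(d_1+\dots+d_k)\big|^2\le(2+\log_2N)^2\sum_{j=1}^N\|d_j\|_{H^1}^2 .$$

*Proof.* Add zero terms so that there are $2^\ell$ of them, with $\ell\le1+\log_2N$. For a dyadic block $I\subset\{1,\dots,2^\ell\}$ put $d_I=\sum_{j\in I}d_j$. Each set $\{1,\dots,k\}$ is a disjoint union of at most $\ell+1$ dyadic blocks. By the Cauchy–Schwarz inequality,
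$$\max_k\big|\nabla(d_1+\dots+d_k)\big|^2\le(\ell+1)\sum_I|\nabla d_I|^2,$$
where the sum runs over all dyadic blocks. By orthogonality, the sum of $\|d_I\|_{H^1}^2$ over the blocks of a given length equals $\sum_j\|d_j\|_{H^1}^2$. There are $\ell+1$ lengths, and integration gives the result. □

## References

[1] L. Ambrosio, Transport equation and Cauchy problem for BV vector fields, *Invent. Math.* 158 (2004), 227–260.

[2] L. A. Caffarelli, The regularity of free boundaries in higher dimensions, *Acta Math.* 139 (1977), 155–184.

[3] L. A. Caffarelli, The obstacle problem revisited, *J. Fourier Anal. Appl.* 4 (1998), 383–402.

[4] L. A. Caffarelli and A. Friedman, Continuity of the temperature in the Stefan problem, *Indiana Univ. Math. J.* 28 (1979), 53–70.

[5] L. A. Caffarelli, A. Petrosyan and H. Shahgholian, Regularity of a free boundary in parabolic potential theory, *J. Amer. Math. Soc.* 17 (2004), 827–869.

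[6] J. Cheeger and A. Naber, Quantitative stratification and the regularity of harmonic maps and minimal currents, *Comm. Pure Appl. Math.* 66 (2013), 965–990.

[7] C. Collins, I. Kim and S. Munoz, Space-time geometry of Hele-Shaw flow, arXiv:2608.16509.

[8] N. David and B. Perthame, Free boundary limit of a tumor growth model with nutrient, *J. Math. Pures Appl.* 155 (2021), 62–82.

[9] G. Duvaut, Résolution d'un problème de Stefan (fusion d'un bloc de glace à zéro degré), *C. R. Acad. Sci. Paris Sér. A* 276 (1973), 1461–1463.

[10] C. M. Elliott and V. Janovský, A variational inequality approach to Hele-Shaw flow with a moving boundary, *Proc. Roy. Soc. Edinburgh Sect. A* 88 (1981), 93–107.

[11] X. Fernández-Real and R. Tione, Improved regularity of second derivatives for subharmonic functions, arXiv:2110.02602.

[12] A. Figalli, X. Ros-Oton and J. Serra, Generic regularity of free boundaries for the obstacle problem, *Publ. Math. IHÉS* 132 (2020), 181–292.

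[13] A. Figalli, X. Ros-Oton and J. Serra, The singular set in the Stefan problem, *J. Amer. Math. Soc.* 37 (2024), 305–389.

[14] A. Friedman, *Variational Principles and Free-Boundary Problems*, Wiley, New York, 1982.

[15] S. D. Howison, Bubble growth in porous media and Hele-Shaw cells, *Proc. Roy. Soc. Edinburgh Sect. A* 102 (1986), 141–148.

[16] M. Jacobs, Lagrangian solutions to the porous media equation and reaction diffusion systems, arXiv:2208.01792.

[17] D. Jerison and C. E. Kenig, The inhomogeneous Dirichlet problem in Lipschitz domains, *J. Funct. Anal.* 130 (1995), 161–219.

[18] B. S. Kashin and A. A. Saakyan, *Orthogonal Series*, Amer. Math. Soc., Providence, 1989.

[19] D. Kinderlehrer and L. Nirenberg, Regularity in free boundary problems, *Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4)* 4 (1977), 373–391.

[20] E. Lindgren and R. Monneau, Pointwise regularity of the free boundary for the parabolic obstacle problem, arXiv:1305.7349.

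[21] A. Mellet, B. Perthame and F. Quirós, A Hele-Shaw problem for tumor growth, *J. Funct. Anal.* 273 (2017), 3061–3093.

[22] R. Monneau, On the number of singularities for the obstacle problem in two dimensions, *J. Geom. Anal.* 13 (2003), 359–389.
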